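\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{convention}{Convention}

\begin{document}

\title{Complete intersections of multiplicity two in affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a polynomial ring over a field and let $I$ be an ideal such that $I/I^2$ is generated by $n\ge 2$ elements. We prove that $I=(g_1,\dots,g_n,h)$ with $h^2\in(g_1,\dots,g_n)$. The same holds for finitely generated ideals of $R[X]$ containing a monic polynomial, over any commutative ring $R$. Hence every local complete intersection of codimension $n\ge2$ in affine space with trivial conormal bundle carries a double structure which is a complete intersection. Boraty\'nski's theorem gave multiplicity $(n-1)!$. We show that two is the optimal multiplicity for every $n\ge3$.
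\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a polynomial ring over a field and let $I$ be an ideal with $I=(f_1,\dots,f_n)+I^2$. Murthy \cite{Mu} asked whether $I$ is generated by $n$ elements. Mohan Kumar \cite{MK} proved that it is when $n\ge\dim A/I+2$. Mandal \cite{Ma1} extended this to ideals of $R[X]$ containing a monic polynomial.

With no hypothesis on the dimension, one has had to replace $I$ by a smaller ideal
\[
I^{(m)}=(f_1,\dots,f_{n-1})+I^m .
\]
Boraty\'nski \cite{Bo} showed that for $m=(n-1)!$ this ideal is the image of a projective module of rank $n$. It is then generated by $n$ elements, by the Quillen--Suslin theorem. So a local complete intersection with free conormal module is a set theoretic complete intersection, with multiplicity $(n-1)!$. This raises a quantitative question.

\begin{question}\label{q1}
Let $I\subset A$ be a local complete intersection ideal of height $n$ with $I/I^2$ free. What is the least multiplicity of a complete intersection with the same radical as $I$? Is it bounded independently of $n$ and of the number of variables?
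\end{question}

Multiplicity two occurs in the work of Zeng \cite{Ze}. He considers a regular ring $B$ of dimension $d$ containing an infinite field, and an ideal of even height $n$ which is the image of a module $P$ with $P\oplus B\cong B^{n+1}$. He proves that $I^{(2)}$ is a complete intersection when $2n\ge d+3$, the range in which Euler class groups apply.

An approach free of such a range was proposed by Fasel \cite{Fa} and pursued by Mandal \cite{Ma2}. They attach to $I$ a point of the quadric $\sum X_iY_i=Z(1-Z)$ and move it to the origin by orthogonal transformations. The intended conclusion was that $f_1,\dots,f_n$ lift to generators of $I$. This conclusion is false, and it was withdrawn (see \cite{Ma3} and the erratum to \cite{Fa}).

We keep the quadric and the orthogonal transformations, but we transport a different object: a line tangent to the quadric. Its contact of order two produces a double structure, and Question \ref{q1} receives a complete answer.

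\begin{theorem}\label{thmA}
Let $A$ be a polynomial ring over a field and $I$ an ideal of $A$. Alternatively, let $A=R[X]$ for any commutative ring $R$, and let $I$ be a finitely generated ideal containing a monic polynomial. Suppose $I/I^2$ is generated by $n\ge2$ elements. Then
\[
I=(g_1,\dots,g_n,h)\quad\text{with}\quad h^2\in J:=(g_1,\dots,g_n).
\]
If $I/I^2$ is free of rank $n$, one can arrange that $I/J\cong A/I$.
\end{theorem}

In particular $I^2\subset J\subset I$. For a local complete intersection, $J$ is a double structure of the kind used by Ferrand and Szpiro \cite{Sz}. It is in general not of the form $I^{(2)}$, and the next theorem shows that it cannot be.

\begin{theorem}\label{thmB}
For every $n\ge3$ there is a smooth connected closed subvariety of a complex affine space, of codimension $n$, whose ideal $I$ has $I/I^2$ free and satisfies the following.
\begin{enumerate}
\item If $n\ne4$, the multiplicities of the complete intersections with radical $I$ are exactly the positive even integers.
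\item For any choice of $f_1,\dots,f_n$, the ideal $I^{(m)}$ is generated by $n$ elements only if $(n-1)!$ divides $m$.
\end{enumerate}
\end{theorem}

Taking $m=1$ in (2) shows that $I$ itself is not generated by $n$ elements. We make no claim of priority for this consequence. Its role here is to show that $h$ cannot be dropped from Theorem \ref{thmA}.

We also treat certain ideals whose conormal module is only stably free (Corollary \ref{cor3}), and ideals in smooth affine algebras of any dimension (Corollary \ref{cor4}). We do not settle whether a local complete intersection in affine space with an arbitrary conormal module is a set theoretic complete intersection.

All rings are commutative. If $J\subset I$ are ideals of a Noetherian ring with the same radical, we say that $J$ has multiplicity $m$ when $(A/J)_{\mathfrak p}$ has $m$ times the length of $(A/I)_{\mathfrak p}$ for each minimal prime $\mathfrak p$ of $I$.

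\section{Main theorem}

Let $I$ be a finitely generated ideal of a ring $A$ with $I=(f_1,\dots,f_n)+I^2$. By Nakayama's lemma there is $z\in I$ with $(1-z)I\subset(f_1,\dots,f_n)$. Then $I=(f_1,\dots,f_n,z)$, and $z(1-z)=\sum c_if_i$ for some $c_i\in A$. The vectors
\begin{equation}\label{eq1}
x=(f_1,\dots,f_n,z),\qquad y=(c_1,\dots,c_n,z-1)
\end{equation}
have dot product zero, and their entries together generate $A$. So Theorem \ref{thmA} is a case of the following question.

\begin{question}\label{q2}
Let $I=(x_0,\dots,x_n)$. Suppose that $\sum x_iy_i=0$ and $I+(y_0,\dots,y_n)=A$. When can $n+1$ generators of $I$ be chosen so that the square of one lies in the ideal generated by the others?
\end{question}

The ideals studied in \cite{Ze} are those for which $y$ alone is unimodular. We will show that the answer is positive over $R[X]$ as soon as $x_0$ is monic.

\begin{convention}
Fix $n\ge2$. Vectors are columns indexed by $0,\dots,n$, with standard basis $e_0,\dots,e_n$. A \emph{pair} over $A$ consists of $x,y\in A^{n+1}$ such that $x\cdot y=0$ and the entries of $x$ and $y$ together generate $A$. A \emph{frame} of the pair is a triple $(a,b,M)$ with $a,b\in A^{n+1}$ and $M\in GL_{n+1}(A)$ such that
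\[
a\cdot b=1,\qquad a\cdot y+b\cdot x=0,\qquad Ma=e_0 .
\]
\end{convention}

The first two equations say that $(x+\lambda a)\cdot(y+\lambda b)=\lambda^2$. Thus the line through $(x,y)$ with direction $(a,b)$ touches the quadric $x\cdot y=0$ to order exactly two. Our first lemma turns this into generators.

\begin{lemma}\label{lm1}
Let $(x,y)$ be a pair with a frame $(a,b,M)$, and let $I$ be the ideal generated by the entries of $x$. Write $Mx=(h,g_1,\dots,g_n)$ and $J=(g_1,\dots,g_n)$. Then $I=J+(h)$ and $h^2\in J$. If $I/I^2$ is a projective $A/I$-module of rank $n$, then $I/J\cong A/I$.
\end{lemma}

\begin{proof}
Since $M$ is invertible, $I=J+(h)$. Modulo $J$ we have $x\equiv hM^{-1}e_0=ha$. Hence
\[
0=x\cdot y\equiv h(a\cdot y)=-h(b\cdot x)\equiv-h^2(a\cdot b)=-h^2 .
\]
So $h^2\in J$, and therefore $I^2\subset J$.

Now assume that $I/I^2$ is projective of rank $n$ over $\bar A=A/I$. The vector $\bar y\in\bar A^{n+1}$ is unimodular. So $w\mapsto w\cdot x$ induces a surjection $\bar A^{n+1}/\bar A\bar y\to I/I^2$ between projective modules of rank $n$, which must be an isomorphism.

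The functional $w\mapsto w\cdot\bar a$ on $\bar A^{n+1}$ is onto, and it kills $\bar y$ because $a\cdot y=-b\cdot x\in I$. Its kernel is spanned by rows $1,\dots,n$ of $M$. It therefore defines a surjection $I/I^2\to\bar A$ with kernel $J/I^2$.
\end{proof}

To find frames we use three kinds of \emph{moves} on pairs. Below, $G\in GL_{n+1}(A)$, $G^*$ is its inverse transpose, and $S$ is an alternating matrix, that is, skew-symmetric with zero diagonal:
\[
\text{(I) }(x,y)\mapsto(Gx,G^*y),\qquad
\text{(II) }(x,y)\mapsto(x,\,y+Sx),
\]
\[
\text{(III) }(x,y)\mapsto(x+Sy,\,y).
\]
Each move takes pairs to pairs and is undone by a move of the same kind. Move (III) changes the ideal generated by $x$. Nevertheless frames can be carried along.

\begin{lemma}\label{lm2}
Each move induces a bijection between the frames of a pair and the frames of its image. These bijections commute with ring homomorphisms. Moreover, a pair in which $x_0$ is a unit can be moved to $(e_0,0)$ and has a frame.
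\end{lemma}

\begin{proof}
For the three kinds of moves, send $(a,b,M)$ respectively to
\[
(Ga,\ G^*b,\ MG^{-1}),\qquad (a,\ b+Sa,\ M),\qquad \big(a+Sb,\ b,\ M(1-Sbb^{t})\big).
\]
The first two equations of a frame are preserved, because $w\cdot Sw=0$ and $w\cdot Sw'=-w'\cdot Sw$ for all $w,w'$. The third is clearly preserved in cases (I) and (II). In case (III), the identity $b^tSb=0$ shows that $1-Sbb^t$ has inverse $1+Sbb^t$, and that
\[
(1-Sbb^t)(a+Sb)=a+Sb-Sb\,(b\cdot a)=a .
\]
The formulas for $G^{-1}$ and $-S$ give the inverse maps.

If $x_0$ is a unit, a move (I) makes $x=e_0$, and then $y_0=0$. Move (II) with $S=e_0y^t-ye_0^t$ now makes $y=0$. The pair $(e_0,0)$ has the frame $a=b=e_1$, with $M$ the permutation matrix exchanging $e_0$ and $e_1$.
\end{proof}

The next two statements follow the pattern of the Quillen--Suslin proof of Serre's conjecture: a local step, then patching.

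\begin{lemma}\label{lm3}
Let $R$ be a local ring and let $(x,y)$ be a pair over $R[T]$ with $x_0$ monic. Then finitely many moves take it to $(e_0,0)$.
\end{lemma}

\begin{proof}
A monic polynomial lies in only finitely many maximal ideals of $R[T]$, since the quotient by it is finite over $R$. Call a maximal ideal \emph{bad} if it contains all the $x_i$. There are finitely many bad ideals, and none of them contains all the $y_i$.

By the Chinese remainder theorem, choose $\lambda$ such that $y_0-\lambda y_1\notin\mathfrak n$ for every bad $\mathfrak n$ with $y_1\notin\mathfrak n$. Adding $T^Kx_0$ to $\lambda$ with $K$ large keeps this property and makes $x_1+\lambda x_0$ monic. Apply the move (I) which replaces $x_1$ by $x_1+\lambda x_0$ and $y_0$ by $y_0-\lambda y_1$. Then exchange the indices $0$ and $1$. The bad ideals are unchanged, and $x_0$ is again monic. In addition, no bad ideal now contains all of $y_1,\dots,y_n$.

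Let $\Sigma$ be the finite set of maximal ideals containing the new $x_0$. Choose an alternating matrix $S$, with row $0$ and column $0$ equal to zero, such that:
\begin{itemize}
\item $S\equiv0$ modulo each member of $\Sigma$ that is not bad;
\item $Sy\not\equiv0$ modulo each bad ideal.
\end{itemize}
To achieve the second condition at a bad $\mathfrak n$, take $j\ge1$ with $y_j\notin\mathfrak n$ and $l\ge1$ with $l\ne j$; this uses $n\ge2$. Then require $S\equiv e_le_j^t-e_je_l^t$ modulo $\mathfrak n$.

Move (III) with this $S$ leaves $x_0$ unchanged. After it, no member of $\Sigma$ contains all of $x_1,\dots,x_n$. Adding a suitable combination of $x_2,\dots,x_n$ to $x_1$, we may assume that $x_1$ lies in no member of $\Sigma$. Then $x_0$ and $x_1$ generate $R[T]$, so a move (I) makes $x_0=1$. Lemma \ref{lm2} finishes the proof.
\end{proof}

The proof of the following proposition is Quillen's patching argument \cite{Qu}, in the form used for algebras in \cite{BCW}.

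\begin{prop}\label{prop1}
Let $R$ be any ring and let $p(T)=(x,y)$ be a pair over $R[T]$ with $x_0$ monic. If $p(0)$ has a frame over $R$, then so does $p(1)$.
\end{prop}

\begin{proof}
Let $\mathfrak c$ be the set of $c\in R$ with the following property. For every $R$-algebra $C$ and all $t,t'\in C$ with $t'-t\in cC$, if $p(t)$ has a frame over $C$ then so does $p(t')$. This set is an ideal, and it suffices to prove that $\mathfrak c=R$.

Let $\mathfrak m$ be a maximal ideal of $R$. By Lemma \ref{lm3} there are $s\notin\mathfrak m$ and a sequence of moves over $R_s[T]$ taking $p(T)$ to $(e_0,0)$. For an element $t$ of an $R_s$-algebra, substitute $t$ for $T$ in these moves. Lemma \ref{lm2} gives a bijection $\Phi_t$ from the frames of $p(t)$ to the frames of $(e_0,0)$.

Regard a frame as the tuple of entries of $a,b,M,M^{-1}$. Frames of $p(T)$ are then the solutions of finitely many polynomial equations over $R[T]$. Let $C_0$ be the $R[T]$-algebra defined by these equations, and let $F$ be the universal frame over $C_0$. With a new variable $U$, put
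\[
F(U)=\Phi_{T+U}^{-1}\Phi_T(F).
\]
This is a frame of $p(T+U)$ over $(C_0)_s[U]$, and $F(0)=F$. For large $k$, the tuple $F(s^kU)$ therefore lifts to a tuple $F'(U)$ over $C_0[U]$ with $F'(0)=F$.

Consider the equations which say that $F'(U)$ is a frame of $p(T+s^kU)$. They hold for $U=0$, and they hold after inverting $s$. Hence they hold in $C_0[U]$ once $U$ is replaced by $s^lU$ with $l$ large. So $p(T+s^{k+l}U)$ has a frame over $C_0[U]$.

Any frame of $p(t)$ over $C$ is the image of $F$ under a homomorphism $C_0\to C$ sending $T$ to $t$. It follows that $s^{k+l}\in\mathfrak c$. Thus $\mathfrak c$ lies in no maximal ideal.
\end{proof}

We can now answer Question \ref{q2}. The substitution used in the proof is Mandal's (see \cite[Proposition 4.1]{Ma2}).

\begin{theorem}\label{thm1}
Let $R$ be any ring, $A=R[X]$ and $n\ge2$. Every pair $(x,y)$ over $A$ with $x_0$ monic has a frame. Consequently the ideal $I=(x_0,\dots,x_n)$ can be written as $(g_1,\dots,g_n,h)$ with $h^2\in(g_1,\dots,g_n)$.
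\end{theorem}

\begin{proof}
Let $d$ be the degree of $x_0$. Substitute $X-T+T^{-1}$ for $X$ to get a pair over $A[T,T^{-1}]$. Apply move (I) with $G=\operatorname{diag}((-T)^d,1,\dots,1)$. The entry of index $0$ in the first vector becomes
\[
\xi=(-T)^d\,x_0(X-T+T^{-1}).
\]
This lies in $A[T]$. It is monic of degree $2d$ in $T$, and its constant term is $(-1)^d$. In particular $T$ is a unit modulo $\xi$, so
\[
A[T,T^{-1}]=A[T]+\xi A[T,T^{-1}].
\]

Moves (I) and (II) allow us to add arbitrary multiples of $\xi$ to $x_1,\dots,x_n$ and to $y_1,\dots,y_n$. The only other entry that changes is $y_0$. So we may assume that $x_j,y_j\in A[T]$ for all $j\ge1$. Then $\xi y_0=-\sum_{j\ge1}x_jy_j$ lies in $A[T]$. As the constant term of $\xi$ is a unit, $y_0\in A[T]$ too.

The ideal of $A[T]$ generated by all the entries contains $\xi$ and a power of $T$, so it is the unit ideal. We have thus obtained a pair $p(T)$ over $A[T]$ whose entry $x_0=\xi$ is monic in $T$.

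The entry $x_0$ of $p(0)$ is a unit, so $p(0)$ has a frame by Lemma \ref{lm2}. By Proposition \ref{prop1}, applied over the ring $A$, the pair $p(1)$ has a frame. Setting $T=1$ in the moves above shows that $p(1)$ is obtained from the original pair by moves over $A$. Hence the original pair has a frame. The last assertion follows from Lemma \ref{lm1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We may assume $I\ne0$ and $I\ne A$. A nonzero ideal of a polynomial ring over a field contains a polynomial that is monic in the last variable, after a change of variables. So it is enough to treat the second case.

Let $f\in I$ be monic and write $I=(f_1,\dots,f_n)+I^2$. Replacing $f_1$ by $f_1+f^k$ for a large $k\ge2$, we may assume that $f_1$ is monic. Apply Theorem \ref{thm1} and Lemma \ref{lm1} to the pair \eqref{eq1}.
\end{proof}

\begin{coro}\label{cor2}
Let $A$ and $I$ be as in Theorem \ref{thmA}, with $A$ Noetherian. Suppose $I$ is a local complete intersection of height $n\ge2$ and $I/I^2$ is free.
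\begin{enumerate}
\item There is a complete intersection $J$ with $I^2\subset J\subset I$ and $J:I=I$. In other words, $I$ is self-linked.
\item Every positive even integer is the multiplicity of a complete intersection with the same radical as $I$.
\end{enumerate}
\end{coro}

\begin{proof}
Take $J$ from Theorem \ref{thmA}. It has $n$ generators and the same radical as $I$, so it is a complete intersection. Since $I/J\cong A/I$, we have $J:I=I$, and $J$ has multiplicity two.

For $r\ge1$, the ideal $I^{(r)}$ is generated by the regular sequence $f_1,\dots,f_{n-1},f_n^r$ at every prime containing $I$. So it satisfies the same hypotheses as $I$, and it has multiplicity $r$. Applying the first paragraph to $I^{(r)}$ gives multiplicity $2r$.
\end{proof}

Theorem \ref{thm1} also applies when the conormal module is not assumed to be free.

\begin{coro}\label{cor3}
Let $A$ be a polynomial ring over a field and $I$ a local complete intersection ideal of height $n\ge2$. Suppose that $I$ is generated by $n+1$ elements and that $\bigwedge^n(I/I^2)\cong A/I$. Then $I$ is self-linked. In particular it is a set theoretic complete intersection.
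\end{coro}

\begin{proof}
Write $I=(x_0,\dots,x_n)$ with $x_0\ne0$. After changing variables and scaling, $x_0$ is monic. The kernel of $(A/I)^{n+1}\to I/I^2$ is a direct summand isomorphic to the inverse of $\bigwedge^n(I/I^2)$. So it is generated by a unimodular vector $\bar y$.

Lift $\bar y$ to $y\in A^{n+1}$. Then $x\cdot y\in I^2$, so after changing $y$ by a vector with entries in $I$ we have $x\cdot y=0$. Now $(x,y)$ is a pair. Apply Theorem \ref{thm1} and Lemma \ref{lm1}.
\end{proof}

Finally we turn to smooth affine algebras. Let $A$ be one, over an infinite field of characteristic different from $2$. We use two known results.
\begin{itemize}
\item Every finitely generated projective $A[T]$-module is extended from $A$ (Lindel \cite{Li}).
\item For a split semisimple group $H$, every Zariski locally trivial $H$-torsor over $A[T]$ is extended from $A$ (Asok, Hoyois and Wendt \cite[\S3.3]{AHW}).
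\end{itemize}

\begin{prop}\label{prop2}
For such an algebra $A$, a pair $p(T)$ over $A[T]$ has a frame whenever $p(0)$ has one.
\end{prop}

\begin{proof}
Equip $A[T]^{n+1}\oplus A[T]^{n+1}$ with the quadratic form $(a,b)\mapsto a\cdot b$. Then $p=p(T)$ is a unimodular isotropic vector, and $W=p^\perp/A[T]p$ is a quadratic space of rank $2n$. The first two equations of a frame say that $(a,b)$ lies in $p^\perp$ and has norm $1$.

Locally, $p$ pairs to a unit with some standard basis vector $e$. Both $W$ and $e^\perp/\langle e\rangle$ are then isometric to the orthogonal complement of $\langle p,e\rangle$. So $W$ is Zariski locally hyperbolic. Its discriminant double cover is Zariski locally trivial, hence trivial because $A[T]$ is normal. Thus $W$ comes from a Zariski locally trivial $SO_{2n}$-torsor, and it is extended from $A$.

Let $(a_0,b_0,M_0)$ be a frame of $p(0)$. Since $W$ is extended, the class of $(a_0,b_0)$ extends to a vector of norm $1$ in $W$. Lift this vector to $(a,b)\in p^\perp$. After subtracting a multiple of $p$, the lift specializes to $(a_0,b_0)$ at $T=0$.

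The projective module $A[T]^{n+1}/A[T]a$ is extended from $A$, and it is free at $T=0$. So it is free, and $Ma=e_0$ for some invertible $M$.
\end{proof}

Let $Q_{2n}(A)$ be the set of $(f,c,z)\in A^n\times A^n\times A$ with $\sum f_ic_i=z(1-z)$. \emph{Homotopy} is the equivalence relation on this set generated by $v(0)\sim v(1)$ for $v(T)\in Q_{2n}(A[T])$. The homotopy class of $(f,c,z)$ is the obstruction class studied in \cite{Fa,Ma2}.

\begin{coro}\label{cor4}
Let $A$ be a smooth affine algebra over an infinite field of characteristic different from $2$, and let $n\ge2$. In each of the following cases, $I=(g_1,\dots,g_n,h)$ with $h^2\in(g_1,\dots,g_n)$.
\begin{enumerate}
\item $I=(f_1,\dots,f_n,z)\subset A$, where $(f,c,z)\in Q_{2n}(A)$ is homotopic to the origin.
\item $I\subset A[T]$, where $I/I^2$ is generated by $n$ elements and $I+(T)=A[T]$.
\end{enumerate}
\end{coro}

\begin{proof}
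(1) Formula \eqref{eq1} turns points of $Q_{2n}$ into pairs. The origin gives $(0,-e_n)$, which has the frame $(e_0,e_0,1)$. By Proposition \ref{prop2}, applied in both directions along each homotopy, the pair attached to $(f,c,z)$ has a frame.

(2) Since $I^2+(T)=A[T]$, we may change $f_1$ by an element of $I^2$ so that $f_1(0)=1$. The pair \eqref{eq1} then has a frame at $T=0$ by Lemma \ref{lm2}. It has one over $A[T]$ by Proposition \ref{prop2}.

In both cases Lemma \ref{lm1} applies.
\end{proof}

\begin{remark}
Corollary \ref{cor4} places no restriction on $\dim A$. So in every dimension, vanishing of the obstruction class gives $n$ generators after one doubling.
\end{remark}

\section{Optimality}

Let $n\ge3$. Consider the complex affine space of all $(t,q)$, where $t\in\mathbb C^n$ and $q\colon\mathbb C^n\to\mathbb C^n$ is given by $n$ quadratic forms. Let $A$ be its coordinate ring, and put
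\[
F(t,q)=q(t)-t,\qquad V=\{(t,q): F(t,q)=0,\ t\ne0\}.
\]
The map $F$ is a submersion. Indeed, its derivative in $t$ is $-1$ where $t=0$, and its derivative in $q$ is onto where $t\ne0$. So $F^{-1}(0)$ is smooth of codimension $n$, and the linear space $t=0$ is one of its connected components.

It follows that $V$ is a smooth closed subvariety. It is connected, being a bundle of affine spaces over $\mathbb C^n\setminus\{0\}$. If $I$ is its ideal, the components of $F$ form a basis of $I/I^2$.

Let $\mathbb S$ be the unit sphere in $\mathbb C^n$. For $t\in\mathbb S$ and $s\in\mathbb C^n$ define
\[
p(t,s)=(t,q_{t,s}),\qquad q_{t,s}(w)=\Big(\sum_i w_i\bar t_i\Big)^2(t+s).
\]
Then $F(p(t,s))=s$, so $p(t,s)\in V$ if and only if $s=0$.

A continuous map $\mathbb S\to\mathbb C^n\setminus\{0\}$ has a degree. A continuous map $\phi\colon\mathbb S\times\mathbb S\to\mathbb C^n\setminus\{0\}$ has a bidegree $(d_1,d_2)$, given by its degrees in the two variables. The maps $t\mapsto\phi(t,t)$ and $t\mapsto\phi(t,-t)$ both have degree $d_1+d_2$, since the antipodal map of $\mathbb S$ has degree one.

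\begin{lemma}\label{lm4}
Let $g=(g_1,\dots,g_n)$ generate an ideal with radical $I$ and multiplicity $m$. Then $\phi(t,s)=g(p(t,s))$ has bidegree $(-m,m)$ on $\mathbb S\times\mathbb S$.
\end{lemma}

\begin{proof}
For fixed $t$, the map $s\mapsto p(t,s)$ parametrizes an affine subspace of dimension $n$. This subspace meets $V$ only at $s=0$, and transversally. Since $A/(g)$ is Cohen--Macaulay, the zero of $s\mapsto g(p(t,s))$ at the origin has length $m$. This length is its topological degree, so $d_2=m$.

Next, $p(t,-t)=(t,0)$, and no point with $q=0$ lies in $V$. So $t\mapsto\phi(t,-t)$ extends over the unit ball without zeros. Hence $d_1+d_2=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
(1) Every positive even multiplicity occurs, by Corollary \ref{cor2}.

Conversely, suppose that multiplicity $m$ occurs. By Hopf \cite{Ho}, a map $S^{2n-1}\times S^{2n-1}\to S^{2n-1}$ of bidegree $(d_1,d_2)$ yields a map $S^{4n-1}\to S^{2n}$ of Hopf invariant $\pm d_1d_2$. By Lemma \ref{lm4} there is therefore a map of Hopf invariant $\pm m^2$. By Adams \cite{Ad}, an odd Hopf invariant occurs only for $n=1,2,4$. So $m$ is even.

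(2) Suppose $I^{(m)}=(g_1,\dots,g_n)$. Put $\pi(w)=(w_1,\dots,w_{n-1},w_n^m)$, a map of degree $m$. In the localization of $A$ at $1+I$, both $F$ and $f=(f_1,\dots,f_n)$ generate $I$, and both $g$ and $\pi(f)$ generate $I^{(m)}$. So on a neighbourhood of $V$ we have
\[
f=\beta F,\qquad g=\alpha\,\pi(f)
\]
for matrices $\alpha,\beta$ of regular functions. These matrices are invertible along $V$, because all four systems of generators are minimal at each point of $V$.

Fix a small $s\ne0$ and evaluate at $p(t,s)$. This gives continuous maps $\alpha,\beta\colon\mathbb S\to GL_n(\mathbb C)$ with
\[
g(p(t,s))=\alpha(t)\,\pi\big(\beta(t)s\big).
\]
Let $k_\alpha$ and $k_\beta$ be the degrees of the first columns of $\alpha$ and $\beta$. The map $(t,t')\mapsto\alpha(t)\pi(\beta(t')s)$ has bidegree $(k_\alpha,mk_\beta)$. Restricting it to the diagonal and using Lemma \ref{lm4}, we get
\[
-m=k_\alpha+mk_\beta .
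\]
By Bott \cite{Bt}, the image of $\pi_{2n-1}(U(n))\to\pi_{2n-1}(S^{2n-1})=\mathbb Z$ is $(n-1)!\,\mathbb Z$. So $(n-1)!$ divides $k_\alpha$ and $k_\beta$, and hence it divides $m$.
\end{proof}

\begin{remark}
A complete intersection of multiplicity one with radical $I$ would be $I$ itself, which (2) excludes for all $n\ge3$, including $n=4$. Together with Corollary \ref{cor2}, this answers Question \ref{q1}: multiplicity two always suffices, and over $\mathbb C$ it is needed in every codimension $n\ge3$.
\end{remark}

\end{document}
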